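\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Existence result for the $H$-system\\ on non-simply connected surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study the $H$-system on a compact Riemann surface $\Sigma$, whose boundary may be empty:
$$\Delta u=2u_x\wedge u_y\quad\text{in }\Sigma,\qquad u=0\quad\text{on }\partial\Sigma,$$
where $u$ takes values in $\R^3$. We prove that there is a solution whose image does not lie in a unit sphere if and only if $\Sigma$ is not simply connected. In particular, Wente's uniqueness theorem fails on every smooth multiply connected planar domain. The proof is variational and uses the topological join of many disjoint curves. No symmetry and no condition on the conformal structure is needed.
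\end{abstract}

\section{Introduction}

Let $\Sigma$ be a compact connected Riemann surface with smooth, possibly empty, boundary. The homogeneous $H$-system for a map $u:\Sigma\to\R^3$ is
\begin{equation}\label{H}
\Delta u=2u_x\wedge u_y\quad\text{in }\Sigma,\qquad u=0\quad\text{on }\partial\Sigma,
\end{equation}
where $z=x+\ii y$ is any local holomorphic coordinate.

The system comes from geometry: its conformal solutions parametrize branched surfaces of constant mean curvature $1$. It has been studied extensively in connection with Plateau's problem and Rellich's conjecture \cite{w69,bc84,str}. Problem \eqref{H} is also the limit problem for solutions with small boundary data \cite{bc85}.

Some solutions are explicit. Let
$$\mathsf s(z)=\frac{(2x,2y,|z|^2-1)}{1+|z|^2}$$
be the inverse stereographic projection. If $\Sigma$ is closed, $c\in\R^3$ and $f$ is meromorphic, then $c+\mathsf s\circ f$ solves \eqref{H}. We call a solution \emph{spherical} if its image lies in a sphere of radius $1$. On a closed surface the spherical solutions are exactly the maps just described. If $\partial\Sigma\neq\emptyset$, the only one is $u=0$ (see Section 2).

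The solutions of \eqref{H} are the critical points of
\begin{equation}\label{E}
E(u)=\frac12\int_\Sigma|\nabla u|^2+\frac23\int_\Sigma u\cdot u_x\wedge u_y .
\end{equation}
This functional is conformally invariant and does not satisfy the Palais--Smale condition. Compactness is lost through spheres which bubble off, and each of them carries the energy
$$\beta:=\frac{4\pi}3 .$$

Wente \cite{w75} proved in 1975 that $u=0$ is the only solution on a simply connected planar domain, and he constructed non-zero solutions on annuli. This raises the question whether every domain which is not simply connected carries a non-zero solution. Our main result answers it, on all compact Riemann surfaces. For $a>0$ we write
$$\mathcal A_a=\{x+\ii y:\ x\in\R/2\pi\Z,\ |y|<a\}.$$

\begin{theorem}\label{main}
Problem \eqref{H} has a non-spherical solution if and only if $\Sigma$ is not simply connected.

More precisely, there is an absolute constant $C$ with the following property. If $\mathcal A_a$ embeds holomorphically in $\Sigma$ and the curve $\{y=0\}$ is not null-homologous in $\Sigma$, then \eqref{H} has a non-spherical solution with
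$$\int_\Sigma|\nabla u|^2\le C\left(1+a^{-2}\right).$$
\end{theorem}

The two main special cases are the following.

\begin{corollary}\label{planar}
Let $\Omega\subset\R^2$ be a smooth bounded domain. The system $\Delta u=2u_x\wedge u_y$ has a non-zero solution in $H^1_0(\Omega;\R^3)$ if and only if $\Omega$ is not simply connected.
\end{corollary}

\begin{corollary}\label{closed}
On every closed Riemann surface of positive genus, the $H$-system has a non-constant solution which is not a branched covering of a round sphere of radius $1$.
\end{corollary}

We do not claim that these solutions are conformal maps.

As far as we know, all previous existence results require a special conformal structure. Wente's solutions use the rotational symmetry of the annulus. Takahashi \cite{tak} found several solutions on multiply connected domains under conditions on their conformal type. Ge \cite{ge} treated a related problem, with mixed boundary conditions, on domains with small holes; see also \cite{gh}. On closed surfaces, the constant mean curvature surfaces of Wente \cite{w86} and Kapouleas \cite{kap} give non-spherical solutions, but the conformal structure is an outcome of the construction and cannot be prescribed.

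There is a well-known analogy between \eqref{H} and the Dirichlet problem for $-\Delta v=v^{(n+2)/(n-2)}$, $v>0$. For that equation Coron \cite{cor} treated domains with a small hole, and Bahri and Coron \cite{bac} treated all domains with non-trivial reduced $\Z_2$-homology. Corollary \ref{planar} is the counterpart of the Bahri--Coron theorem. Recent applications of their method, such as \cite{mn,cma}, concern positive solutions of scalar equations. Two new obstacles appear for \eqref{H}.

The first is that bubbles need not attract each other. A bubble of \eqref{H} carries a frame in $SO(3)$. The interaction of two bubbles can have either sign, and its leading term vanishes when the frames coincide; see the expansions in \cite{iso,cm}. Moreover, test functions modelled on the barycenter sets of $\Sigma$ must allow the bubbles to collide, and the convexity inequalities which control collisions in \cite{bac} are not available.

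The second is that bubbles of every degree exist. On a closed surface there are also genuine spherical solutions, exactly at the levels where compactness fails.

To deal with the first obstacle we use an idea from the study of the Toda system, in the form given to it by Battaglia \cite{bat}, who builds on \cite{bdm,bjmr}. There, components whose interaction is hard to control are made to concentrate on \emph{disjoint curves}. The test functions are parametrized by a \emph{topological join}, and retractions of the surface onto the curves show that the topology of the join survives in the sub-levels.

Here we take $k$ disjoint parallel copies $\gamma_1,\dots,\gamma_k$ of a homologically non-trivial curve, and we put one bubble on each. The parameter space is the cone over $\gamma_1\star\dots\star\gamma_k$, and no collision ever occurs. We then let the frame of a bubble depend \emph{holomorphically} on its position, turning $m$ times along the curve. This cancels the pole of the interaction and turns it into the Fej\'er kernel of order $m$. For large $m$ and $k=2m$, the whole family lies below the level $k\beta$.

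The role of the retraction is played by a map $\theta:\Sigma\to\Sph^1$. Multiplying its values at the concentration points gives a circle-valued function of an almost critical point. By Abel's theorem this function extends continuously to the spherical solutions, which removes the second obstacle. Finally we argue by induction on the number of bubbles, following the scheme of \cite{bac}. If all solutions were spherical, our family could not lie below $k\beta$. Since the bubbles are ordered, a factor $k!$ appears in this argument, so we use real coefficients.

Section 2 collects notation and known results. In Section 3 we construct the test functions. Section 4 describes Palais--Smale sequences and the sub-levels near the multiples of $\beta$. In Section 5 we construct the circle-valued maps, and in Section 6 we compute the cohomology of the parameter space. Section 7 contains some examples and the proof of Theorem \ref{main}.

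\section{Notation and preliminaries}

We fix a conformal metric on $\Sigma$; it is used only to define distances, averages and the $L^p$ norms $\|\cdot\|_p$. If $\partial\Sigma\ne\emptyset$ we set $X=H^1_0(\Sigma;\R^3)$. Otherwise we set $X=H^1(\Sigma;\R^3)/\R^3$, and we identify it with the space of maps with zero average. In both cases $X$ is a Hilbert space with norm $\|u\|^2=\int_\Sigma|\nabla u|^2$. Sub-levels are open:
$$E^c=\{u\in X:\ E(u)<c\}.$$
We write $|\nabla u|^2$ also for the energy measure of $u$. Measures carry the norm $Lip'$ dual to Lipschitz functions, which metrizes weak convergence of bounded sequences of positive measures. The dot product is extended to $\C^3$ \emph{bilinearly}. Cohomology is singular, with real coefficients, and $\omega$ is the generator of $H^1(\Sph^1)$ with integral $1$.

For smooth maps let
$$V(u,v,w)=\frac12\int_\Sigma u\cdot(v_x\wedge w_y+w_x\wedge v_y).$$

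\begin{theorem}[\cite{w69,bc84}; \cite{top,ge} for general surfaces]\label{wente}
The form $V$ extends to a bounded symmetric trilinear form on $X$. Weak solutions of \eqref{H} in $X$ are smooth in the interior of $\Sigma$ and continuous up to the boundary.
\end{theorem}

Thus $E$ is smooth on $X$, $E'$ is Lipschitz on bounded sets, and
\begin{equation}\label{der}
E'(u)=\langle u,\cdot\rangle+2V(u,u,\cdot),\qquad 6E(u)-2E'(u)u=\|u\|^2 .
\end{equation}
For a smooth function $\chi$ on $\Sigma$, Leibniz's rule gives
\begin{equation}\label{comm}
|V(u,\chi v,w)-V(\chi u,v,w)|\le C_\chi\|u\|_4\|v\|_4\|w\|.
\end{equation}

Let $u$ be a solution with $|u-c|=1$. Then $|\nabla u|^2=-(u-c)\cdot\Delta u=-2(u-c)\cdot u_x\wedge u_y$. This forces $u=c+\mathsf s\circ f$ with $f$ meromorphic. If $\partial\Sigma\neq\emptyset$, then $f$ is constant on the boundary, so $u=0$. If $\Sigma$ is closed, then $\|u\|^2=8\pi\deg f$. In both cases a spherical solution has a degree $d\ge0$, and $E(u)=d\beta$.

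\begin{theorem}[\cite{w75} for the disc, \cite{bc85} for the sphere]\label{simply}
If $\Sigma$ is simply connected, every solution of \eqref{H} is spherical.
\end{theorem}

\begin{theorem}[\cite{bc85}]\label{quant}
Let $D$ be the unit disc and let $w_n$ be bounded in $H^1_0(D;\R^3)$, with $\Delta w_n-2(w_n)_x\wedge(w_n)_y\to0$ in $H^{-1}$. Then every limit point of $\int_D|\nabla w_n|^2$ is an integer multiple of $8\pi$.
\end{theorem}

We parametrize the bubbles of degree one by null vectors. Let $N\in\C^3\setminus\{0\}$ satisfy $N\cdot N=0$. Then $N=\mu(\mathsf Re_1+\ii\mathsf Re_2)$ for unique $\mu>0$ and $\mathsf R\in SO(3)$. We set
\begin{equation}\label{bubble}
U_N(z)=\mathsf R\big(\mathsf s(z/\mu)-e_3\big)=\frac{2\re(N\bar z)-2\re N\wedge\im N}{|z|^2+\mu^2},\qquad b_N(z)=2\re\frac Nz .
\end{equation}
The map $U_N$ solves the $H$-system on $\C$. Its Dirichlet integral is $8\pi$, and $\int_\C U_N\cdot(U_N)_x\wedge(U_N)_y=-4\pi$. For fixed $r>0$ we have $U_N=b_N+O(|N|^2)$ in $C^2(\{|z|\ge r\})$.

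Let $\phi_s$ be the flow of $-\nabla E/(1+\|\nabla E\|)$. It is globally defined and $E$ does not increase along it.

\begin{lemma}\label{defo}
If $E$ has no Palais--Smale sequence at any level in $[c,c']$, then the inclusion $E^c\subset E^{c'}$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
The norm of $E'$ is bounded below on $\{c\le E\le c'\}$. Hence $\phi_s(E^{c'})\subset E^c$ for some $s$, and both sets are forward invariant.
\end{proof}

From now on we suppose that $\mathcal A=\mathcal A_a\subset\Sigma$ is as in Theorem \ref{main}.

\begin{lemma}\label{theta}
There is a smooth map $\theta:\Sigma\to\Sph^1\subset\C$ which has degree $\kappa\neq0$ on the curves $\{y=\mathrm{const}\}$ of $\mathcal A$. If $\Sigma$ is closed, $\theta$ can be chosen so that, for every non-constant meromorphic function $f$, the product
$$\theta[f]:=\prod_{z\in f^{-1}(q)}\theta(z),$$
taken with multiplicities, does not depend on $q\in\C\cup\{\infty\}$.
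\end{lemma}

\begin{proof}
The group $H_1(\Sigma;\Z)$ is free. So there is a closed real $1$-form $\alpha$ with integer periods and with non-zero period on $\{y=0\}$. Put $\theta=\exp(2\pi\ii\int\alpha)$. If $\Sigma$ is closed, take $\alpha$ harmonic. It is then the real part of a holomorphic form. The trace of that form under $f$ is a holomorphic form on the Riemann sphere, hence zero, and so $\theta[f]$ is constant in $q$. This is the classical half of Abel's theorem.
\end{proof}

For constant $f$ we put $\theta[f]=1$.

Finally we describe the parameter space. Let $\gamma_i=\{y=y_i\}$, $i=1,\dots,k$, be disjoint curves in $\mathcal A$. A point of the cone over $\gamma_1\star\dots\star\gamma_k$ is a formal sum $\sum_it_i\delta_{z_i}$, with $t_i\ge0$ and $z_i=x_i+\ii y_i\in\gamma_i$. We identify it with the point $\zeta\in\C^k$ given by $\zeta_i=t_ie^{\ii x_i}$. We truncate the cone and filter it by the number of atoms:
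$$P=\{\zeta\in\C^k:\ |\zeta_i|\le k+1\text{ for all }i\},\qquad P_{-1}=\partial P,$$
$$P_j=\partial P\cup\{\zeta\in P:\ \text{at most $j$ coordinates of $\zeta$ are non-zero}\},\qquad\Omega_j=P_j\setminus P_{j-1},$$
for $j=0,\dots,k$. In particular $P_k=P$ and $\Omega_0=\{0\}$.

\section{Mapping the join into sub-levels of $E$}

In this section we construct the test functions. Their properties are summarized in the following theorem.

\begin{theorem}\label{test}
There exist an integer $2\le k\le C(1+a^{-2})$, with $C$ absolute, disjoint curves $\gamma_1,\dots,\gamma_k$ as above, and continuous maps $\Phi_\lambda:P\to X$, $\lambda>0$, with $\Phi_\lambda(0)=0$, such that the following hold as $\lambda\to0$, uniformly in $\zeta\in P$:
\begin{enumerate}
\item[(i)] $E(\Phi_\lambda(\zeta))=\beta\sum_i(3t_i^2-2t_i^3)+o(1)$;
\item[(ii)] $\|E'(\Phi_\lambda(\zeta))\|\le\sqrt{8\pi}\sum_i|t_i-t_i^2|+o(1)$;
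\item[(iii)] $\Phi_\lambda(\zeta)\to0$ in $L^2$, and $|\nabla\Phi_\lambda(\zeta)|^2-8\pi\sum_it_i^2\delta_{z_i}\to0$ in $Lip'$.
\end{enumerate}
Moreover, for all small $\lambda$,
\begin{enumerate}
\item[(iv)] $\max_PE\circ\Phi_\lambda<k\beta$.
\end{enumerate}
\end{theorem}

Note that
\begin{equation}\label{cubic}
1-(3t^2-2t^3)=(1-t)^2(1+2t)\ge(1-t)^2\qquad\text{for }t\ge0 .
\end{equation}
Also $3t^2-2t^3\le-k$ for $t=k+1$. So (i) gives
\begin{equation}\label{levels}
E\circ\Phi_\lambda\le j\beta+o(1)\quad\text{on }P_j,\qquad j=-1,0,\dots,k .
\end{equation}

The construction depends on an integer $m\ge1$ and on a number $0<\tau\le\min\{a/4,1/m\}$, both chosen in Lemma \ref{neg}. Put
$$k=2m,\qquad y_i=\frac{i\tau}k,\qquad r=\frac\tau{5k}.$$
For any choice of points $z_i\in\gamma_i$, the discs of radius $2r$ centered at the $z_i$ are disjoint and lie in $\{|y|<a/2\}$. Define
$$\mathsf n(z)=(\cos mz,\ \sin mz,\ \ii),\qquad g(z)=\frac12\cot\frac z2,$$
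$$F(z)=\frac{\sin^2(mz/2)}{\sin^2(z/2)}=\sum_{|l|<m}(m-|l|)e^{\ii lz}.$$
We have $\mathsf n(z)\cdot\mathsf n(w)=\cos m(z-w)-1$ and $g'(z)=-1/(4\sin^2(z/2))$. So $\mathsf n(z)$ is a null vector, and
\begin{equation}\label{key}
\mathsf n(z)\cdot\mathsf n(w)\,g'(z-w)=\tfrac12F(z-w).
\end{equation}
The right-hand side has no pole at $z=w$. This is what allows a bubble to overtake another one on a nearby curve.

Fix a smooth function $\chi=\chi(y)$ with compact support in $(-a,a)$, with $\chi=1$ for $|y|\le a/2$ and $|\chi'|\le4/a$. Fix a smooth cut-off $\eta$ on $\C$, equal to $1$ on $\{|z|\le r\}$ and supported in $\{|z|<2r\}$. Given $\zeta\in P$, set
$$N_i=\lambda\mathsf n(z_i),\qquad U_i=U_{N_i}(\cdot-z_i),\qquad b_i=b_{N_i}(\cdot-z_i),\qquad\eta_i=\eta(\cdot-z_i),$$
$$\Gamma(z)=2\re\sum_it_i\,\mathsf n(z_i)\,g(z-z_i),\qquad h=\lambda\chi\Gamma,$$
and
\begin{equation}\label{Phi}
\Phi_\lambda(\zeta)=\sum_it_i\eta_iU_i+\Big(h-\sum_it_i\eta_ib_i\Big),
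\end{equation}
extended by zero outside $\mathcal A$. The poles cancel in the bracket, which is therefore smooth and is $O(\lambda)$ in $C^1$. The map $\Phi_\lambda(\zeta)$ is a sum of $k$ terms, the $i$-th being $t_i$ times a continuous periodic function of $x_i$ with values in $X$. Hence $\Phi_\lambda$ is well defined and continuous on $P$.

Theorem \ref{test} will follow from two lemmas. In the first, the error terms may depend on $a,m,\tau$, but not on $\zeta$.

\begin{lemma}\label{exp}
We have
$$E(\Phi_\lambda(\zeta))=\beta\sum_i(3t_i^2-2t_i^3)+\lambda^2Q(x,t)+O(\lambda^3),$$
where
$$Q(x,t)=2\pi\sum_{i\ne l}(t_i-2t_i^2)\,t_l\re F(z_i-z_l)+\frac12\int_{\mathcal A}\chi'(y)^2|\Gamma|^2 .$$
\end{lemma}

\begin{lemma}\label{neg}
There is an absolute constant $C_0$ such that, if $m\ge C_0(1+a^{-2})$ and $\tau$ is small enough, then $Q(x,\mathbf 1)\le-1$ for all $x\in(\R/2\pi\Z)^k$. Here $\mathbf 1=(1,\dots,1)$.
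\end{lemma}

\begin{proof}[Proof of Lemma \ref{exp}]
Let $u=\Phi_\lambda(\zeta)$, $D_i=\{|z-z_i|<r\}$ and $\mathcal A'=\mathcal A\setminus\bigcup_iD_i$. Let $\nu$ be the outer normal of $D_i$. On $\mathcal A'$ we have $u=h+O(\lambda^2)$ and $h=O(\lambda)$, both in $C^1$. On $D_i$ we have
$$u=t_iU_i+\varphi_i,\qquad\varphi_i:=h-t_ib_i,$$
where $\varphi_i$ is harmonic near $\overline D_i$ and is $O(\lambda)$ in $C^1$.

On $\partial D_i$, in polar coordinates, $b_i=\frac2r(\re N_i\cos\vartheta+\im N_i\sin\vartheta)$ and $\partial_\nu b_i=-b_i/r$. Only the linear part of $\varphi_i$ pairs with these functions, so
\begin{equation}\label{I}
I_i:=\int_{\partial D_i}b_i\cdot\partial_\nu\varphi_i=-\int_{\partial D_i}\varphi_i\cdot\partial_\nu b_i=4\pi\re\big(N_i\cdot\partial_z\varphi_i(z_i)\big).
\end{equation}
Since $g(z)=1/z-z/12+\dots$, we have
$$\partial_z\varphi_i(z_i)=-\frac{t_i}{12}N_i+\sum_{l\ne i}t_lN_l\,g'(z_i-z_l).$$
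Using $N_i\cdot N_i=0$ and \eqref{key}, we get
\begin{equation}\label{I2}
I_i=2\pi\lambda^2\sum_{l\neq i}t_l\re F(z_i-z_l).
\end{equation}
On $\partial D_i$ we may replace $U_i$ by $b_i$, with an error $O(\lambda^2)$ in $C^1$. Green's formulas and \eqref{I} then give
\begin{equation}\label{green}
\int_{D_i}\nabla U_i\cdot\nabla\varphi_i=I_i+O(\lambda^3),\qquad\int_{D_i}\varphi_i\cdot\Delta U_i=-2I_i+O(\lambda^3).
\end{equation}

We first compute the Dirichlet integral. Put
$$K_i=\int_{\C\setminus D_i}|\nabla b_i|^2=-\int_{\partial D_i}b_i\cdot\partial_\nu b_i .$$
By \eqref{bubble}, $\int_{D_i}|\nabla U_i|^2=8\pi-K_i+O(\lambda^3)$. Hence
$$\int_{D_i}|\nabla u|^2=t_i^2(8\pi-K_i)+2t_iI_i+\int_{D_i}|\nabla\varphi_i|^2+O(\lambda^3).$$
On $\mathcal A'$ we integrate by parts. The map $\Gamma$ is harmonic there, so
$$-\int_{\mathcal A'}\chi\Gamma\cdot\Delta(\chi\Gamma)=\int_{\mathcal A}(\chi')^2|\Gamma|^2.$$
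In the boundary terms we write $h=t_ib_i+\varphi_i$, and the mixed terms cancel by \eqref{I}. Therefore
$$\int_{\mathcal A'}|\nabla u|^2=\lambda^2\int_{\mathcal A}(\chi')^2|\Gamma|^2+\sum_i\Big(t_i^2K_i-\int_{D_i}|\nabla\varphi_i|^2\Big)+O(\lambda^3).$$
Adding up,
\begin{equation}\label{dir}
\|u\|^2=\sum_i(8\pi t_i^2+2t_iI_i)+\lambda^2\int_{\mathcal A}(\chi')^2|\Gamma|^2+O(\lambda^3).
\end{equation}

We turn to the cubic term. The contribution of $\mathcal A'$ is $O(\lambda^3)$. On $D_i$ we expand trilinearly. Permuting the three arguments only produces integrals over $\partial D_i$, which are $O(\lambda^3)$. The terms with at least two factors $\varphi_i$ are $O(\lambda^3)$ as well, because $\int_{D_i}|U_i|=O(\lambda)$. Using the equation of $U_i$ and \eqref{green}, we find
\begin{align*}
\int_{D_i}u\cdot u_x\wedge u_y&=-4\pi t_i^3+3t_i^2\int_{D_i}\varphi_i\cdot(U_i)_x\wedge(U_i)_y+O(\lambda^3)\\
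&=-4\pi t_i^3-3t_i^2I_i+O(\lambda^3).
\end{align*}
The lemma follows from this, \eqref{dir} and \eqref{I2}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{neg}]
Since $F(0)=m^2$ and $k=2m$,
$$\sum_{i\ne l}F(x_i-x_l)=\sum_{|p|<m}(m-|p|)\Big|\sum_ie^{\ii px_i}\Big|^2-km^2\ge mk^2-km^2=\frac{mk^2}2,$$
where we have kept only the term $p=0$. The function $F$ is entire and periodic. So, for $\tau$ small depending on $m$,
$$\sum_{i\ne l}\re F(z_i-z_l)\ge\frac{mk^2}4\qquad\text{for all }x.$$

For $y>0$ we have $g(z)=-\frac\ii2\big(1+2\sum_{p\ge1}e^{\ii pz}\big)$, and $g$ is odd. Hence
$$\int_0^{2\pi}|g(x+\ii y)|^2dx\le\frac\pi2\Big(1+\frac2{|y|}\Big)\qquad\text{for }y\ne0.$$
On the support of $\chi'$ we have $|y-y_i|\ge a/4$. Moreover $|\mathsf n(z_i)|=\sqrt2\cosh(my_i)\le\sqrt2\cosh1$. For $t=\mathbf 1$ it follows that
$$\frac12\int_{\mathcal A}(\chi')^2|\Gamma|^2\le C\,\frac1a\Big(1+\frac1a\Big)k^2\le C_0(1+a^{-2})k^2$$
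with absolute constants. If $m\ge C_0(1+a^{-2})$, we obtain $Q(x,\mathbf 1)\le-\big(\frac\pi2-1\big)mk^2\le-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{test}]
Take the least integer $m$ allowed by Lemma \ref{neg}, and a corresponding $\tau$. Lemma \ref{exp} gives (i).

The function $Q$ is continuous. So $Q\le-1/2$ for all $x$ and all $t$ in some neighborhood of $\mathbf 1$. There Lemma \ref{exp} gives $E\circ\Phi_\lambda\le k\beta-\lambda^2/2+O(\lambda^3)$. Outside this neighborhood, \eqref{cubic} and (i) give $E\circ\Phi_\lambda\le k\beta-c+o(1)$ with $c>0$. This proves (iv).

By \eqref{Phi}, $\Phi_\lambda(\zeta)=\sum_it_iw_i+O(\lambda)$ in $X$, where the maps $w_i=\eta_iU_i$ have disjoint supports. This gives (iii). The error of $w_i$ in the $H$-system is pointwise $O(\lambda)$, so $E'(w_i)\to0$. Finally, $\|w_i\|^2\to8\pi$ and
$$E'(t_iw_i)=(t_i-t_i^2)\langle w_i,\cdot\rangle+t_i^2E'(w_i),$$
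which gives (ii).
\end{proof}

\section{Analysis of sub-levels and Palais--Smale sequences}

We now study the loss of compactness. The first result extends Theorem \ref{quant} to $\Sigma$. It is proved by a standard localization, which we include for completeness.

\begin{theorem}\label{PS}
Let $E(u_n)\to c$ and $E'(u_n)\to0$. Then there are a solution $u$ of \eqref{H} and points $p_1,\dots,p_L\in\Sigma$, with $L\ge0$ and repetitions allowed, such that along a subsequence
$$u_n\rightharpoonup u\ \text{ in }X,\qquad|\nabla u_n|^2\rightharpoonup|\nabla u|^2+8\pi\sum_{l=1}^L\delta_{p_l}.$$
Moreover $c=E(u)+L\beta$.
\end{theorem}

\begin{proof}
By \eqref{der}, $u_n$ is bounded and $\|u_n\|^2\to6c$. We may assume that $u_n\rightharpoonup u$. Then $v_n=u_n-u\to0$ in $L^4$, and we may assume that $|\nabla v_n|^2$ converges weakly to a measure $\mu$.

For smooth $\psi\in X$ we have $|V(v_n,w,\psi)|\le C_\psi\|v_n\|_2\|w\|$. By density, $V(v_n,\cdot,\psi)\to0$ in $X'$ for every $\psi\in X$. It follows first that $E'(u)=0$, and then that
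$$E'(v_n)=E'(u_n)-E'(u)-4V(u,v_n,\cdot)\to0 .$$
Also $|\nabla u_n|^2\rightharpoonup|\nabla u|^2+\mu$. It remains to identify $\mu$.

Let $\xi,\tilde\xi$ be smooth cut-offs with $\tilde\xi=1$ on the support of $\xi$. Test $E'(v_n)$ with $\xi^2v_n$, and move the cut-offs by means of \eqref{comm}. This gives
$$\|\xi v_n\|^2=-2V(\xi v_n,\xi v_n,\tilde\xi v_n)+o(1)\le C\|\tilde\xi v_n\|\,\|\xi v_n\|^2+o(1).$$
Hence there is $c_0>0$ such that $\mu$ vanishes near every point $p$ with $\mu(\{p\})<c_0$. So $\mu$ is a finite sum of atoms.

Let $p$ be an atom. Choose a coordinate disc around $p$, or a half-disc if $p\in\partial\Sigma$, whose closure contains no other atom. Call its interior $D$. Let $\xi$ be a cut-off supported in this neighborhood and equal to $1$ near $p$. Then $\xi v_n\in H^1_0(D;\R^3)$. By \eqref{comm}, and since $\nabla v_n\to0$ in $L^2$ away from the atoms,
$$E'(\xi v_n)\psi=E'(v_n)(\xi\psi)+2V\big(v_n,\xi(\xi-1)v_n,\psi\big)+o(1)\|\psi\|=o(1)\|\psi\|$$
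for $\psi\in H^1_0(D;\R^3)$. The domain $D$ is conformal to the unit disc. By Theorem \ref{quant} and conformal invariance, $\mu(\{p\})=\lim\|\xi v_n\|^2$ is a multiple of $8\pi$.

Finally, $6c=\|u\|^2+8\pi L=6E(u)+6L\beta$.
\end{proof}

Let $k$ be as in Theorem \ref{test}. We will argue by contradiction from the following assumption:
\begin{equation}\label{ass}
\text{every solution of \eqref{H} with $E(u)\le(k+1)\beta$ is spherical.}
\end{equation}

\begin{corollary}\label{lattice}
Assume \eqref{ass}. If $E$ has a Palais--Smale sequence at a level $c\le(k+1)\beta$, then $c$ is a non-negative integer multiple of $\beta$.
\end{corollary}

Near these levels, the change of topology takes place in the set of almost critical points. For $0<\sigma<1$ and $0<\e<\sigma$, define the open sets
$$A_j(\sigma)=\{u\in X:\ |E(u)-j\beta|<\sigma,\ \|E'(u)\|<\sigma\},$$
$$W_j=E^{j\beta+\e},\qquad W_j^-=E^{j\beta-\e}.$$

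\begin{lemma}\label{Y}
Fix $\sigma$ and $j$, and let $\e$ be small enough. Then there is an open set $Y_j\subset W_j$ such that the inclusion $Y_j\subset W_j$ is a homotopy equivalence and
$$W_j^-\cup\{u\in W_j:\ \|E'(u)\|\le\sigma/2\}\ \subset\ Y_j\ \subset\ W_j^-\cup A_j(\sigma).$$
\end{lemma}

\begin{proof}
Call $Z$ the set on the left, and put
$$Y_j=\{u\in W_j:\ \phi_s(u)\in W_j^-\cup A_j(\sigma)\text{ for all }s\ge0\}.$$
This set is forward invariant.

By \eqref{der}, $A_j(\sigma)$ is bounded, so $\|E''\|\le M$ on it for some $M$. Consider an arc of a trajectory in $A_j(\sigma)$ along which $\|E'\|$ grows from $\sigma/2$ to $\sigma$, staying between these values. Its length is at least $\sigma/(2M)$, so the energy drops along it by at least $\sigma^2/(4M)$. If $2\e<\sigma^2/(4M)$, there is no such arc in $W_j\setminus W_j^-$. Hence $Z\subset Y_j$.

On $W_j\setminus Z$ the energy decreases at a rate bounded from below. So there is $s_0$ such that every trajectory starting in $W_j$ meets $Z$ before time $s_0$. Thus $\phi_{s_0}(W_j)\subset Y_j$. In the definition of $Y_j$ it is then enough to consider $s\in[0,s_0]$, so $Y_j$ is open. The map $\phi_{s_0}$ is a homotopy inverse of the inclusion.
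\end{proof}

By Lemma \ref{Y} and excision,
\begin{equation}\label{module}
H^*(W_j,W_j^-)\cong H^*(Y_j,W_j^-)\cong H^*\big(Y_j\cap A_j(\sigma),\,W_j^-\cap A_j(\sigma)\big).
\end{equation}
Through the cup product, $H^*(W_j,W_j^-)$ is therefore a module over $H^*(A_j(\sigma))$.

\section{Mapping almost critical points into the circle}

Here we construct the maps which will detect the topology of the curves $\gamma_i$. For $j\ge1$ define
$$\Theta_j:\Omega_j\to\Sph^1,\qquad\Theta_j(\zeta)=\prod_{i:\ \zeta_i\neq0}\theta(z_i).$$

\begin{theorem}\label{psi}
Assume \eqref{ass}. There exist $\sigma\in(0,1)$ and continuous maps $\Psi_j:A_j(\sigma)\to\Sph^1$, $j=1,\dots,k$, with the following property. For $0<\lambda<\sigma$, the set
$$O_j=\{\zeta\in P_j:\ \Phi_\lambda(\zeta)\in A_j(\sigma)\}$$
is contained in $\Omega_j$, and $\Psi_j\circ\Phi_\lambda$ is homotopic to $\Theta_j$ on $O_j$.
\end{theorem}

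We first define $\Psi_j$ on the limits of Palais--Smale sequences. Let $\mathcal Z$ be the product of $L^2(\Sigma;\R^3)$ and the space of measures with the $Lip'$ norm. The map
$$\iota:X\to\mathcal Z,\qquad\iota(u)=(u,|\nabla u|^2),$$
is continuous. Let $\mathcal K_j\subset\mathcal Z$ be the set of the pairs
$$\Big(u,\ |\nabla u|^2+8\pi\sum_{l=1}^{j-d}\delta_{p_l}\Big),$$
where $u=c+\mathsf s\circ f\in X$ is a spherical solution of degree $d\le j$, and $p_l\in\Sigma$. To such a pair we assign the number
$$G_j=\theta[f]\prod_{l=1}^{j-d}\theta(p_l)\in\Sph^1 .$$
This is well defined: $u$ determines $f$ when $d\ge1$, and $\theta[f]=1$ when $d=0$.

\begin{lemma}\label{abel}
The set $\mathcal K_j$ is compact and $G_j$ is continuous on it.
\end{lemma}

\begin{proof}
Take a sequence in $\mathcal K_j$. We must find a subsequence which converges in $\mathcal K_j$ and along which $G_j$ converges to its value at the limit. We may assume that $d$ is constant and that the points $p_l$ converge. If $d=0$, as is always the case when $\partial\Sigma\ne\emptyset$, we are done.

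So let $\Sigma$ be closed and let $u_n=c_n+\mathsf s\circ f_n$ have degree $d\ge1$. Since $u_n$ has zero average, $|c_n|\le1$, and we may assume $c_n\to c$. By Theorem \ref{PS}, along a subsequence,
$$u_n\to u\ \text{ in }L^2,\qquad|\nabla u_n|^2\rightharpoonup|\nabla u|^2+8\pi\sum_{p\in S}m_p\delta_p,$$
with $S$ finite and $m_p$ positive integers. The limit is a solution with $|u-c|=1$, so $u=c+\mathsf s\circ f$. Comparing total masses gives $\deg f+\sum m_p=d$. It remains to show that
\begin{equation}\label{lim}
\theta[f_n]\to\theta[f]\prod_{p\in S}\theta(p)^{m_p}.
\end{equation}

Each point outside $S$ lies in a disc on which, for large $n$, the spherical area of $f_n$ is less than half the area of the sphere. Such a family of meromorphic functions is normal, by Dufresnoy's criterion \cite[Chapter 6]{hay}. Hence $f_n\to f$ locally uniformly on $\Sigma\setminus S$.

Choose $q\notin f(S)$. If $f$ is constant, then $S\ne\emptyset$, so $q$ is not its value. By Hurwitz's theorem, along a subsequence, the divisors $f_n^{-1}(q)$ converge to $f^{-1}(q)+\sum_{p\in S}m_p'\,p$, for some integers $m_p'\ge0$.

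Fix $p\in S$ and a small closed spherical cap $\mathcal C$ centered at $f(p)$, with $q\notin\mathcal C$. Let $D$ be a small disc around $p$ such that $f(\overline D)$ lies in the interior of $\mathcal C$. For large $n$ we have $f_n(\partial D)\subset\mathcal C$. So every point outside $\mathcal C$ has the same number of preimages in $D$ as $q$ has, namely $m_p'$. Every point of $\mathcal C$ has at most $d$ preimages. By the area formula,
$$\Big|\int_D|\nabla u_n|^2-8\pi m_p'\Big|\le2d\,|\mathcal C| .$$
Letting $n\to\infty$ and then shrinking $D$ and $\mathcal C$, we get $m_p'=m_p$. By Lemma \ref{theta} we may compute $\theta[f_n]$ and $\theta[f]$ on the fibers over $q$, and \eqref{lim} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{psi}]
By Lemma \ref{abel} and Tietze's theorem, $G_j$ extends to a continuous function $G_j:\mathcal Z\to\C$.

Let $\sigma_n\to0$ and $u_n\in A_j(\sigma_n)$. By Theorem \ref{PS} and \eqref{ass}, a subsequence of $\iota(u_n)$ converges to a point of $\mathcal K_j$, where $|G_j|=1$. Hence $G_j\circ\iota$ does not vanish on $A_j(\sigma)$ if $\sigma$ is small. We set
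$$\Psi_j=\frac{G_j\circ\iota}{|G_j\circ\iota|}.$$

Now let $\sigma_n,\lambda_n\to0$, and let $\zeta^n\in P_j$ satisfy $\Phi_{\lambda_n}(\zeta^n)\in A_j(\sigma_n)$. By \eqref{levels}, $\zeta^n\in\Omega_j$ for large $n$. By Theorem \ref{test}(i) and \eqref{cubic}, the moduli of its $j$ non-zero coordinates tend to $1$. Along a subsequence, $\zeta^n\to\zeta\in\Omega_j$. By Theorem \ref{test}(iii),
$$\iota(\Phi_{\lambda_n}(\zeta^n))\to\Big(0,\ 8\pi\sum_{i:\ \zeta_i\ne0}\delta_{z_i}\Big)\in\mathcal K_j .$$
So $\Psi_j(\Phi_{\lambda_n}(\zeta^n))$ and $\Theta_j(\zeta^n)$ both tend to $\Theta_j(\zeta)$.

It follows that, for $\sigma$ small and $\lambda<\sigma$, we have $O_j\subset\Omega_j$ and $|\Psi_j\circ\Phi_\lambda-\Theta_j|<1$ on $O_j$. Two maps into $\Sph^1$ which are never antipodal are homotopic.
\end{proof}

\section{The cohomology of the join}

In this section we carry out the only topological computation that we need. Let $\mathbb D=\{\xi\in\C:|\xi|<k+1\}$ and $\mathbb D^*=\mathbb D\setminus\{0\}$. The set $\Omega_j$ is the disjoint union of the manifolds $(\mathbb D^*)^S$, where $S\subset\{1,\dots,k\}$ and $|S|=j$. Since $(P_j,P_{j-1})$ is a compact triangulable pair,
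$$H^*(P_j,P_{j-1})=H^*_c(\Omega_j)=\bigoplus_{|S|=j}H_c^*\big((\mathbb D^*)^S\big).$$
This is a module over $H^*(\Omega_j)$. Let $\partial^*:H^q(P_{j-1},P_{j-2})\to H^{q+1}(P_j,P_{j-1})$ be the connecting homomorphism of the triple.

\begin{theorem}\label{join}
There are non-zero classes $e_j\in H^{2j}(P_j,P_{j-1})$, $j=0,\dots,k$, such that $e_0=1\in H^0_c(\{0\})$ and
$$\Theta_j^*\omega\smile\partial^*e_{j-1}=\pm j\kappa\,e_j,\qquad j=1,\dots,k .$$
\end{theorem}

\begin{proof}
Let $\rho$ be a smooth function on $[0,k+1]$, equal to $1$ near $0$ and to $0$ near $k+1$. Let $e_S\in H_c^{2|S|}((\mathbb D^*)^S)$ be the class of
$$\bigwedge_{i\in S}\Big(\frac{dx_i}{2\pi}\wedge d\rho(t_i)\Big).$$
Its integral is $\pm1$, so it is not zero. The factors have even degree, so their order is irrelevant. Put $e_j=\sum_{|S|=j}e_S$.

For the closed subset $\{0\}\subset\mathbb D$, the connecting homomorphism $H^0_c(\{0\})\to H^1_c(\mathbb D^*)$ sends $1$ to $[d\rho]$. The stratum $(\mathbb D^*)^S$ is adjacent in $P_j\setminus P_{j-2}$ exactly to the strata $(\mathbb D^*)^{S\setminus\{i\}}$, $i\in S$. By naturality and the K\"unneth formula, the component of $\partial^*e_{j-1}$ on $(\mathbb D^*)^S$ is
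$$\sum_{i\in S}d\rho(t_i)\wedge e_{S\setminus\{i\}},$$
up to an overall sign which depends only on conventions.

On the same component, $\Theta_j^*\omega$ is the class of $\kappa\sum_{l\in S}dx_l/2\pi$, by Lemma \ref{theta}. In the product of the two sums only the terms with $l=i$ survive. There are $j$ of them, and each equals $\kappa e_S$.
\end{proof}

\section{Examples and conclusion}

We first illustrate the energy bound in Theorem \ref{main}.

\begin{example}
Suppose that a smooth bounded domain $\Omega\subset\C$ contains $\{r_1<|w|<r_2\}$ and does not contain the whole disc $\{|w|\le r_1\}$. The map $z\mapsto\sqrt{r_1r_2}\,e^{\ii z}$ embeds $\mathcal A_a$ with $a=\frac12\log(r_2/r_1)$. So there is a non-zero solution whose energy is bounded in terms of $r_2/r_1$ only. The ratio may be arbitrarily close to $1$, and the other holes of $\Omega$ play no role.
\end{example}

\begin{example}
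A torus is conformal to $\C/2\pi(\Z+\varsigma\Z)$ with $\im\varsigma\ge\sqrt3/2$, and it contains $\mathcal A_a$ with $a=\pi\im\varsigma$. So all tori carry non-spherical solutions with a common energy bound.
\end{example}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
If $\Sigma$ is simply connected, Theorem \ref{simply} applies. Otherwise $\Sigma$ is neither a disc nor a sphere, so its interior contains a simple closed curve which is not null-homologous. A tubular neighborhood of this curve is conformal to some $\mathcal A_a$. It is therefore enough to prove the second statement.

Let $k$ and $\Phi_\lambda$ be given by Theorem \ref{test}. We show that \eqref{ass} is false. This gives a non-spherical solution with $\|u\|^2=6E(u)\le8\pi(k+1)\le C(1+a^{-2})$.

\medskip
\emph{Step 1: choice of the parameters.} Assume \eqref{ass}. Take $\sigma$ and $\Psi_j$ from Theorem \ref{psi}. By Theorem \ref{wente} there is $\varrho>0$ such that $E(u)\ge\|u\|^2/4$ for $\|u\|\le\varrho$. Choose $\e<\min\{\sigma,\varrho^2/4,\beta/2\}$ so small that Lemma \ref{Y} applies for $j=1,\dots,k$.

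Let $\zeta\in P_j$ with $j\geq 1$, and suppose $E(\Phi_\lambda(\zeta))\ge j\beta-\e$. For small $\lambda$, \eqref{levels} gives $\zeta\in\Omega_j$. By Theorem \ref{test}(i) and \eqref{cubic},
$$\beta\sum_{i:\ \zeta_i\ne0}(1-t_i)^2\le\e+o(1).$$
Theorem \ref{test}(ii) then gives $\|E'(\Phi_\lambda(\zeta))\|\le C_k\sqrt\e+o(1)$. We decrease $\e$ so that $C_k\sqrt\e<\sigma/4$. Finally we fix $\lambda<\sigma$ so small that $\Phi=\Phi_\lambda$ satisfies Theorem \ref{test}(iv) and
\begin{equation}\label{incl}
\Phi(P_{-1})\subset W_0^-,\qquad\Phi(P_0)\subset W_0,\qquad\Phi(P_j)\subset Y_j\subset W_j\quad(j=1,\dots,k).
\end{equation}
This is possible by \eqref{levels} and Lemma \ref{Y}. Since $W_{j-1}\subset W_j^-$, the map $\Phi$ induces homomorphisms
$$\Phi^*:H^*(W_j,W_j^-)\to H^*(P_j,P_{j-1}),\qquad j=0,\dots,k.$$

\emph{Step 2: compatibility with products.} We claim that, for $j\ge1$ and $b\in H^*(W_j,W_j^-)$,
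\begin{equation}\label{nat}
\Phi^*\big(\Psi_j^*\omega\smile b\big)=\Theta_j^*\omega\smile\Phi^*b,
\end{equation}
where the product on the left is defined by \eqref{module}.

Let $O'=\{\zeta\in P_j:\Phi(\zeta)\in W_j^-\}$. By \eqref{incl} and Lemma \ref{Y}, the sets $O_j$ and $O'$ form an open cover of $P_j$. The set $P_j\setminus O'$ is compact and lies in $O_j\subset\Omega_j$. Hence $\Phi^*$ factors through
$$H^*(P_j,O')\cong H^*(O_j,O_j\cap O')\cong H^*(\Omega_j,\Omega_j\cap O')\longrightarrow H^*_c(\Omega_j).$$
In $H^*(O_j,O_j\cap O')$, the pull-back of $\Psi_j^*\omega\smile b$ is the product of $(\Psi_j\circ\Phi)^*\omega$ and the pull-back of $b$. By Theorem \ref{psi}, $(\Psi_j\circ\Phi)^*\omega=\Theta_j^*\omega$ on $O_j$. The last two maps in the display are linear over $H^*(\Omega_j)$, and \eqref{nat} follows.

\medskip
\emph{Step 3: the induction.} We construct classes $\alpha_j\in H^{2j}(W_j,W_j^-)$ such that
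\begin{equation}\label{ind}
\Phi^*\alpha_j=\pm j!\,\kappa^je_j,\qquad j=0,\dots,k.
\end{equation}
By the choice of $\varrho$ and $\e$, the set $W_0\cap\{\|u\|<\varrho\}$ is open and closed in $W_0$. It contains $\Phi(0)=0$ and does not meet $W_0^-$. Its indicator function defines a class $\alpha_0$ with $\Phi^*\alpha_0=e_0$.

Suppose that $\alpha_{j-1}$ has been constructed. By Corollary \ref{lattice} and Lemma \ref{defo}, the inclusion $W_{j-1}\subset W_j^-$ is a homotopy equivalence. So the connecting homomorphism of the triple $(W_j,W_{j-1},W_{j-1}^-)$ gives a class
$$\partial^*\alpha_{j-1}\in H^{2j-1}(W_j,W_{j-1})\cong H^{2j-1}(W_j,W_j^-).$$
Put $\alpha_j=\Psi_j^*\omega\smile\partial^*\alpha_{j-1}$. The map $\Phi$ sends the triple $(P_j,P_{j-1},P_{j-2})$ into $(W_j,W_{j-1},W_{j-1}^-)$, so $\Phi^*$ commutes with $\partial^*$. By \eqref{nat} and Theorem \ref{join},
$$\Phi^*\alpha_j=\Theta_j^*\omega\smile\partial^*\Phi^*\alpha_{j-1}=\pm j!\,\kappa^je_j .$$
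This proves \eqref{ind}. In particular $\Phi^*\alpha_k\neq0$.

\medskip
\emph{Step 4: the contradiction.} By Theorem \ref{test}(iv), there is $c\in(k\beta-\e,k\beta)$ with $\Phi(P)\subset E^c$. By Corollary \ref{lattice} and Lemma \ref{defo}, $H^*(E^c,W_k^-)=0$. The homomorphism $\Phi^*:H^*(W_k,W_k^-)\to H^*(P_k,P_{k-1})$ factors through this group. Hence $\Phi^*\alpha_k=0$, which contradicts Step 3.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{planar} and \ref{closed}]
On $\overline\Omega$ the only spherical solution is $0$. On a closed surface the spherical solutions are the constants and the branched coverings $c+\mathsf s\circ f$. Both statements therefore follow from Theorem \ref{main}.
\end{proof}

\end{document}
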